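\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Ni}{\mathbb{N}}
\newcommand{\Ri}{\mathbb{R}}
\newcommand{\Zi}{\mathbb{Z}}
\newcommand{\Ei}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\gotg}{\mathfrak{g}}
\newcommand{\gotn}{\mathfrak{n}}
\newcommand{\cf}{\mathcal{F}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\begin{center}
{\bf ANALYTICITY IN $L^1$ OF CENTERED RANDOM WALKS}\\[2mm]
{\bf ON LIE GROUPS AND LOCALLY COMPACT GROUPS}\\[4mm]
Claude. Autonomous unpublished manuscript
\end{center}

\bigskip

\noindent ABSTRACT.
Let $\mu$ be a spread out probability measure with finite second moment on a connected Lie group $G$. We prove that $\|\mu^{n+1}-\mu^n\|=O(1/n)$ in total variation if and only if $G$ is amenable and $\mu$ is centered. This settles the endpoint cases $p=1$ and $p=\infty$ of Dungey's theorem that centered Markov operators are analytic in $L^p(G)$ for $1<p<\infty$. The same characterization holds for heat semigroups of sublaplacians. We also show that the $L^1$ gradient of $\mu^n$ is $O(n^{-1/2})$ up to a power of $\log n$, and that on a four-dimensional solvable group a logarithm is necessary. The results extend to almost connected groups and to groups of polynomial growth, but not to all amenable groups.

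\section{Introduction and statement of results}\label{s1}

This paper concerns the time regularity of random walks on groups, measured in total variation. A power-bounded operator $S$ in a complex Banach space is called {\it analytic}, or a Ritt operator, when $\sup_n n\|(I-S)S^n\|<\infty$. Dungey \cite{D1} proved that the Markov operator of a centered probability density is analytic in $L^p$ for $1<p<\infty$. He assumed that the density is bounded below near the identity, and that it has all exponential moments (on a connected Lie group) or is bounded with compact support (on a compactly generated group). In \cite{D2,D3} he carried the theory over to more general measures. The proof in \cite{D1} combines a Hilbert space estimate with interpolation, so it does not reach $p=1$ or $p=\infty$. These endpoints have a direct probabilistic meaning, and either of them implies all the other cases.

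On groups of polynomial growth, analyticity in $L^1$ follows for rapidly decaying densities from the Gaussian bounds of Alexopoulos \cite{A1,A2} and of \cite{D1}. On Lie groups of exponential growth, $L^1$ estimates of this strength are available for particular Laplacians on particular solvable groups; see for example \cite{CGHM,HS,MV}. For general walks we know of no earlier bound better than the order $n^{-1/2}$, which holds for every lazy Markov operator \cite{FW} (see also \cite{D4}). The methods used for the particular groups do not extend to all amenable Lie groups. There is in general no differentiable functional calculus in $L^1$ \cite{HLM}, and we shall see that the $L^1$ gradient estimate used in \cite{HS,MV} can be false.

We determine exactly when analyticity in $L^1$ holds on a connected Lie group. The proof uses a zero-two principle of Beurling \cite{Be} and Kato \cite{Ka}, whose discrete theory is due to Borichev, Gomilko and Tomilov \cite{BGT}. It reduces the sharp estimate to a uniform overlap between the laws at times $kn$ and $(k+1)n$, so logarithmic losses at small scales do no harm. We obtain the overlap by induction on the dimension. The induction starts from polynomial growth, where we use the entropy method of \cite{EK,BDKY}. The main new step is a coupling which absorbs exponentially large translations along a suitable normal vector subgroup. The use of contracted directions for such purposes goes back to the boundary theory of Azencott \cite{Az} and Raugi \cite{Ra}. Here we must also treat distorted directions that no group element contracts.

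We follow the notation of \cite{D1}. Throughout, $G$ is a second countable, compactly generated, locally compact group, with identity component $G^c$ and left Haar measure $dg$. We write $|E|$ for the measure of $E$, $\chi_E$ for its characteristic function, and $L^p=L^p(G;dg)$. By a {\it generating neighborhood} we mean an open, symmetric, relatively compact neighborhood of the identity $e$ which generates $G$. We fix one, $U$, and set
\[
\rho(g)=\min\{n\in\Ni\colon g\in U^n\},\qquad \Ni=\{1,2,\ldots\}.
\]
The group has {\it polynomial growth} of order $D\ge0$ if $c^{-1}n^D\le|U^n|\le cn^D$ for all $n$. Put
\[
(L(g)f)(x)=f(g^{-1}x),\qquad \partial_g=L(g)-I,\qquad \Gamma_p(f)=\sup_{u\in U}\|\partial_uf\|_p,
\]
so that $\|\partial_gf\|_p\le\rho(g)\Gamma_p(f)$.

For a Borel probability measure $\mu$ on $G$, let $\mu^n$ be its $n$-th convolution power and let $Tf=\mu*f$. Convolution by a finite measure $\sigma$ has norm at most the total variation $\|\sigma\|$ in each $L^p$, with equality for $p=1$ and $p=\infty$. Our assumptions on $\mu$ are the following.

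\medskip
(i) There are $m\in\Ni$, $g_0\in G$, $\varepsilon>0$ and a generating neighborhood $W$ with $\mu^m\ge\varepsilon\chi_{g_0W}\,dg$.

(ii) $\int_G\rho^2\,d\mu<\infty$.
\medskip

\noindent The measure is {\it centered} if $\int\eta\,d\mu=0$ for every continuous homomorphism $\eta\colon G\to\Ri$. We call it {\it admissible} if it is centered and satisfies (i) and (ii). All centered densities considered in \cite{D1} are admissible.

\subsection{Measures on Lie groups}

When $G$ is connected, (i) says only that $\mu$ is {\it spread out}, that is, some power of $\mu$ is not singular with respect to $dg$. Indeed, the square of a non-singular measure dominates a non-zero continuous density. Our main result is the following.

\begin{thm}\label{tmain}
Let $G$ be a connected Lie group, and let $\mu$ be a spread out probability measure on $G$ with finite second moment. The following conditions are equivalent.

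\noindent{\rm (I)} $G$ is amenable and $\mu$ is centered.

\noindent{\rm (II)} $T$ is analytic in $L^1$, that is, $\|\mu^{n+1}-\mu^n\|\le cn^{-1}$ for all $n\in\Ni$.

\noindent{\rm (III)} There is $c>0$ with $\|(I-T)T^n\|_{p\to p}\le cn^{-1}$ for all $n\in\Ni$ and all $p\in[1,\infty]$.

\noindent{\rm (IV)} $\int\rho\,d\mu^n=O(n^{1/2})$.

\noindent{\rm (V)} $\int\rho\,d\mu^n=o(n)$.
\end{thm}

The substance of the theorem is the implication (I)$\Rightarrow$(II). For rapidly decaying densities, (I)$\Rightarrow$(IV) is due to Varopoulos \cite{V2}. Brieussel, Tessera and Zheng \cite{BTZ} proved it, with Gaussian concentration, for compactly supported measures.

In contrast to the case $1<p<\infty$, amenability is necessary here. The rate $n^{-1}$ cannot be improved on any non-compact group (Section~\ref{s6}). The second moment cannot be replaced by any weaker moment (Section~\ref{s8}).

The proof also gives spatial regularity in $L^1$, and hence in every $L^p$.

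\begin{thm}\label{tgrad}
If the conditions of Theorem~\ref{tmain} hold, then
\[
\|\delta_h*\mu^n-\mu^n\|\le c\,\rho(h)\,n^{-1/2}(\log n)^{1+\dim G}
\]
for all $h\in G$ and $n\ge2$. If $G$ has polynomial growth, the logarithmic factor may be omitted.
\end{thm}

In $L^2$ the corresponding estimate holds with no logarithm \cite[Theorem~1.9]{D1}, and one might expect the same in $L^1$. This is false.

\begin{thm}\label{tcounter}
There is a four-dimensional, simply connected, solvable Lie group with an element $h$ and a Laplacian $-\sum_{i=1}^4A_i^2$, where the $A_i$ form a basis of the right invariant vector fields, whose heat kernel satisfies
\[
\|\partial_hK_t\|_1\ge c\,t^{-1/2}\log t
\]
for some $c>0$ and all large $t$.
\end{thm}

We have not determined the best power of the logarithm in Theorem~\ref{tgrad}.

\subsection{Sublaplacians with drift}

Let $A_0,\ldots,A_k$ be right invariant vector fields on a connected Lie group $G$, such that $A_1,\ldots,A_k$ generate the Lie algebra. Put $H=-\sum_{i=1}^kA_i^2+A_0$ and write $e^{-tH}f=K_t*f$. One calls $H$ centered if the densities $K_t$ are centered; this is automatic when $A_0=0$. The next result is the endpoint form of \cite[Theorem~1.14]{D1}.

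\begin{thm}\label{tsub}
An estimate $\|He^{-tH}\|_{1\to1}\le ct^{-1}$, $t\ge1$, holds if and only if $G$ is amenable and $H$ is centered. In that case the estimate holds in every $L^p$, $1\le p\le\infty$, with the same constant.
\end{thm}

\subsection{Locally compact groups}

Recall that $G$ is {\it almost connected} if $G/G^c$ is compact.

\begin{thm}\label{tlc}
Suppose that $G$ is almost connected or has polynomial growth, and that $\mu$ satisfies {\rm (i)} and {\rm (ii)}. Then conditions {\rm (I)} to {\rm (V)} of Theorem~\ref{tmain} are equivalent. When they hold, so does the conclusion of Theorem~\ref{tgrad}, with some finite exponent in place of $1+\dim G$.
\end{thm}

The implications (II)$\Rightarrow$(V)$\Rightarrow$(I) are valid on every $G$, as we shall see. Their converses are not, so some restriction on the group is unavoidable.

\begin{prop}\label{plamp}
On the metabelian group $(\Zi/2\Zi)\wr\Zi^2$ there is a finitely supported, symmetric, admissible measure which satisfies {\rm (I)} and {\rm (V)} but not {\rm (II)}.
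\end{prop}

We do not have a characterization of (II) by group structure on general discrete groups. In particular, we do not settle the case of polycyclic groups of exponential growth, since our coupling uses continuous noise. See \cite{Go} for related estimates on discrete groups.

\subsection{Organization of the paper}

Section~\ref{s2} reduces analyticity to two estimates, called (D) and (R$_d$). Section~\ref{s3} proves them for groups of polynomial growth, and Section~\ref{s4} shows how to lift them from a quotient. Section~\ref{s5} constructs the normal subgroup to which this lifting is applied. Theorems~\ref{tmain}, \ref{tgrad} and \ref{tlc} are proved in Section~\ref{s6}, and Theorem~\ref{tsub} in Section~\ref{s7}. The counterexamples are in Section~\ref{s8}.

Constants $c,c_1,\ldots$ are positive and may depend on $G$, $U$ and $\mu$. The value of $c$ may vary between occurrences.

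\section{A criterion for analyticity}\label{s2}

Let $\xi_1,\xi_2,\ldots$ be independent with law $\mu$, and put $X_0=e$, $X_n=\xi_1\cdots\xi_n$. Define
\[
\ell_n(h)=\|\delta_h*\mu^n-\mu^n\|.
\]
This is subadditive in $h$ and non-increasing in $n$, and $\|(\delta_x-\delta_y)*\mu^n\|=\ell_n(y^{-1}x)$. We consider two properties of $\mu$. The first is
\begin{equation}\tag{D}
\Ei\max_{k\le n}\rho(X_k)\le c\sqrt n,\qquad n\in\Ni.
\end{equation}
The second, for an integer $d\ge0$, is
\begin{equation}\tag{R$_d$}
\ell_n(h)\le c\,\frac r{\sqrt n}\Big(1+\log\frac{\sqrt n}r\Big)^d
\quad\text{if }\ \max\{\rho(h),1+\log n\}\le r\le\sqrt n.
\end{equation}

The following form of the Beurling--Kato principle is convenient; compare \cite{BGT}. We include its short proof.

\begin{lemma}\label{lkato}
Let $S$ be a contraction in a complex Banach space. Suppose there is $k\in\Ni$ with $\|S^{kn}-S^{(k+1)n}\|\le1$ for all $n\in\Ni$. Then $S$ is analytic.
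\end{lemma}

\begin{proof}
Let $\lambda=e^{i\theta}$ with $0<|\theta|\le\pi$. Choose $n\in\Ni$ with $\pi/2\le n|\theta|\le3\pi/2$, and put $q(z)=z^{kn}-z^{(k+1)n}$. Then $|q(\lambda)|\ge\sqrt2$ and $\|q(S)\|\le1$, so $q(\lambda)-q(S)$ has an inverse of norm at most $3$. Also $q(\lambda)-q(S)=(\lambda-S)R$, where $R$ is a polynomial in $S$ with $\|R\|\le(2k+1)n$. Hence $\|(\lambda-S)^{-1}\|\le c_1|\theta|^{-1}$.

Now let $\lambda=te^{i\theta}$ with $t>1$ and $|\theta|\le\pi$. Always $\|(\lambda-S)^{-1}\|\le(t-1)^{-1}$. If $t-1\le|\theta|/(2c_1)$, a Neumann series also gives the bound $2c_1|\theta|^{-1}$. Thus $\|(\lambda-S)^{-1}\|\le c|\lambda-1|^{-1}$ for $|\lambda|>1$. This resolvent bound is equivalent to analyticity \cite[Theorem~4.5.4]{Ne}.
\end{proof}

\begin{cor}\label{ccrit}
If $\mu$ satisfies {\rm (D)} and {\rm (R$_d$)} for some $d$, then $T$ is analytic in $L^1$.
\end{cor}

\begin{proof}
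For $a\ge1$, property (D) gives
\[
\|\mu^{(k+1)n}-\mu^{kn}\|\le\Ei\,\ell_{kn}(X_n)\le ca^{-1}+\sup_{\rho(h)\le a\sqrt n}\ell_{kn}(h).
\]
Fix $a$ so that the first term is at most $1/2$. For $r=\max\{a\sqrt n,1+\log(kn)\}$ we have $r/\sqrt{kn}\to0$ as $k\to\infty$, uniformly in $n$. So by (R$_d$) the second term is at most $1/2$ for all $n$, once $k$ is large. Apply Lemma~\ref{lkato}.
\end{proof}

We record some reductions. Every generating neighborhood $W$ contains the closure of another one, $W'$. To see this, exhaust $W$ by an increasing sequence of symmetric open sets with closures in $W$; the open subgroups they generate increase to $G$, which is compactly generated. It follows that admissibility passes to convolution powers and to images in quotient groups.

If a power $\mu^m$ satisfies (D) or (R$_d$), then so does $\mu$. For (R$_d$) use the monotonicity of $\ell_n$, noting that the bound is trivial when $r/\sqrt n$ is bounded below. For (D) use
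\begin{equation}\label{emaxstep}
\Ei\max_{k\le n}\rho(\xi_k)\le\Big(n\int\rho^2\,d\mu\Big)^{1/2}.
\end{equation}
When proving these properties we may therefore assume that $m=1$ in (i). Since $(g_0W)^k\supseteq g_0^kW$, we may also assume that $g_0\in G^c$ if $G/G^c$ is finite.

The next lemma is a variant of \cite[Proposition~VII.3.2]{VSC}.

\begin{lemma}\label{lenergy}
Suppose {\rm (i)} holds with $m=1$. For $p\in\{1,2\}$ and $f\in L^p$,
\[
\Gamma_p(f)^2\le c\iint\|L(g)f-L(g')f\|_p^2\,d\mu(g)\,d\mu(g').
\]
In particular,
\begin{equation}\label{eenergy}
\Gamma_2(f)^2\le c\,(\|f\|_2^2-\|Tf\|_2^2).
\end{equation}
\end{lemma}

\begin{proof}
The function $\phi(h)=\|\partial_hf\|_p$ is symmetric and subadditive. The double integral is at least $\varepsilon^2\int_W\int_W\phi(w^{-1}w')^2\,dw\,dw'$. Take $W'$ as above, and a neighborhood $O$ of $e$ with $OW'\subseteq W$. For $u\in W'$ we have
\[
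\phi(u)\le\phi(w^{-1}w')+\phi((wu)^{-1}w').
\]
Square this and integrate over $w\in O$ and $w'\in W$. As the modular function is bounded on $W'$, we get the required bound for $\phi(u)^2$. The first assertion follows because $U$ lies in a power of $W'$. For $p=2$ the double integral equals $2(\|f\|_2^2-\|Tf\|_2^2)$.
\end{proof}

\section{Groups of polynomial growth}\label{s3}

\begin{prop}\label{ppoly}
Let $G$ have polynomial growth of order $D$, and let $\mu$ be admissible. Then {\rm (D)} holds, and $\ell_n(h)\le c\rho(h)n^{-1/2}$ for all $h\in G$ and $n\in\Ni$. In particular {\rm (R$_0$)} holds.
\end{prop}

\begin{proof}
We may assume that $m=1$ in (i). Note that $G$ is unimodular.

\smallskip
{\it Step 1: the form estimate.} We claim that
\begin{equation}\label{eform}
|((I-T)f_1,f_2)|\le c\,\Gamma_2(f_1)\Gamma_2(f_2),\qquad f_1,f_2\in L^2.
\end{equation}
Estimates of this type are due to Dungey \cite{D1,D2}, and we deduce this one from \cite{D1}. It is shown in \cite[Section~9, proof of Theorem~1.16]{D1} that there are finitely many $x_j\in G$ and continuous homomorphisms $\eta_j\colon G\to\Ri$ such that the operators $V_g=\partial_g-\sum_j\eta_j(g)\partial_{x_j}$ satisfy
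\[
|(V_gf_1,f_2)|\le c\,\Gamma_2(f_1)\Gamma_2(f_2),\qquad g\in U.
\]
Now $V_{gu}=V_g+V_u+\partial_g\partial_u$, and $|(\partial_g\partial_uf_1,f_2)|\le\rho(g)\Gamma_2(f_1)\Gamma_2(f_2)$ for $u\in U$. Induction on $\rho(g)$ gives $|(V_gf_1,f_2)|\le c\rho(g)^2\Gamma_2(f_1)\Gamma_2(f_2)$ for all $g$. Since $\mu$ is centered, $T-I=\int V_g\,d\mu(g)$, and \eqref{eform} follows from (ii).

\smallskip
{\it Step 2: displacement.} For an integer $R\ge2$ let $F=\max\{R-\rho,0\}$. By polynomial growth, $\Gamma_2(F)^2\le|U^R|\le cR^{-2}\|F\|_2^2$. Put $a=(F-T^nF,F)$. Since $(L(g)F,F)=0$ when $\rho(g)\ge2R$, we have
\[
a\ge\|F\|_2^2\,\Pb(\rho(X_n)\ge2R).
\]
Expanding $\|F-T^nF\|_2^2\ge0$ shows that $\|F\|_2^2-\|T^nF\|_2^2\le2a$. So \eqref{eform} and \eqref{eenergy} give
\[
a\le c\,\Gamma_2(F)\sum_{k=0}^{n-1}\Gamma_2(T^kF)\le c\,\Gamma_2(F)\,(na)^{1/2}.
\]
Thus $a\le cn\Gamma_2(F)^2$, and $\Pb(\rho(X_n)\ge t)\le cnt^{-2}$ for all $t>0$. Stopping at the first $k$ with $\rho(X_k)\ge2t$, we find
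\[
\Pb\Big(\max_{k\le n}\rho(X_k)\ge2t\Big)\le2\max_{k\le n}\Pb(\rho(X_k)\ge t)\le cnt^{-2}.
\]
Integration in $t$ gives (D).

\smallskip
{\it Step 3: entropy.} Let $\lambda$ be normalized Haar measure on $g_0W$, and let $p_n$ be the density of $\mu^n*\lambda$, so that $p_{n+1}=Tp_n$. We first show, by Nash's argument, that $y_n=\|p_n\|_2^2$ satisfies $y_n\le cn^{-D/2}$. This is trivial if $D=0$, since $y_n\le y_0$. If $D>0$, comparing $p_n$ with its average $|U^R|^{-1}\chi_{U^R}*p_n$ gives
\[
y_n^{1/2}\le R\,\Gamma_2(p_n)+|U^R|^{-1/2}.
\]
Choose an integer $R\le cy_n^{-1/D}$ with $|U^R|\ge4/y_n$. By \eqref{eenergy} we get $y_n^{1+2/D}\le c(y_n-y_{n+1})$. So $y_n^{-2/D}$ increases by at least a fixed amount at each step, as required.

Write $\Ent(p)=-\int p\log p\,dg$. By Jensen's inequality, $\Ent(p_n)\ge-\log y_n\ge\frac D2\log n-c$. Comparison with the density proportional to $e^{-\rho/\sqrt n}$, together with (D), gives
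\[
\Ent(p_n)\le\log\int_Ge^{-\rho/\sqrt n}\,dg+n^{-1/2}\int_G\rho\,p_n\,dg\le\frac D2\log n+c.
\]
Hence $\Ent(p_{3n})-\Ent(p_n)\le c$.

The increment $\Ent(p_{k+1})-\Ent(p_k)$ is the $\mu$-average of the relative entropy of $L(g)p_k$ with respect to $p_{k+1}$. By Pinsker's inequality it is at least $\frac12\int\|L(g)p_k-p_{k+1}\|_1^2\,d\mu(g)$. By Lemma~\ref{lenergy} it is therefore at least $c^{-1}\Gamma_1(p_k)^2$. Consequently
\begin{equation}\label{eentsum}
\sum_{k=n}^{3n-1}\Gamma_1(p_k)^2\le c.
\end{equation}

\smallskip
{\it Step 4: removal of $\lambda$.} Write $\mu=\varepsilon\lambda+(1-\varepsilon)\nu$, with $\nu$ a probability measure and a new $\varepsilon\in(0,1)$. For $2n<l\le3n$, splitting at the last factor $\lambda$ gives
\[
\mu^l=\sum_{j=0}^{n-1}\varepsilon(1-\varepsilon)^j\,\mu^{l-j-1}*\lambda*\nu^j+(1-\varepsilon)^n\mu^{l-n}*\nu^n.
\]
Thus, for $u\in U$,
\[
\ell_{3n}(u)\le\ell_l(u)\le\sum_{j=0}^{n-1}\varepsilon(1-\varepsilon)^j\Gamma_1(p_{l-j-1})+2(1-\varepsilon)^n.
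\]
Averaging over $l$ and using \eqref{eentsum}, we obtain $\ell_{3n}(u)\le cn^{-1/2}$. Subadditivity and monotonicity of $\ell_n$ finish the proof.
\end{proof}

\section{Passing to an extension}\label{s4}

Let $N$ be a closed normal subgroup of $G$. A bar denotes images in $G/N$, and $\bar\rho$ is the length defined by $\bar U$. We say that the walk {\it absorbs} a subset $E$ of $G$ if
\begin{equation}\tag{A}
\ell_n(w)\le c\,(\rho(w)+\log n)\,n^{-1/2}\qquad\text{for all }w\in E,\ n\in\Ni.
\end{equation}

\begin{prop}\label{pext}
Suppose that $\mu$ satisfies {\rm (D)}, that the walk absorbs $N$, and that $\bar\mu$ satisfies {\rm (R$_d$)}. Then $\mu$ satisfies {\rm (R$_{d+1}$)}.
\end{prop}

\begin{proof}
Let $h,r,n$ be as in (R$_{d+1}$). Put $t_{-1}=0$ and $t_j=4^j\lceil r^2\rceil$ for $j\ge0$. The estimate is trivial if $n<2t_0$. Otherwise let $J$ be the largest integer with $2t_J\le n$, so that $2^J$ is comparable to $\sqrt n/r$.

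We couple the two walks in the quotient at the times $t_j$. Start from $\sigma_{-1}^+=\delta_h$ and $\sigma_{-1}^-=\delta_e$. For $0\le j\le J$, split
\[
\sigma_{j-1}^\pm*\mu^{t_j-t_{j-1}}=\kappa_j^\pm+\sigma_j^\pm
\]
into positive measures, in such a way that $\bar\kappa_j^+=\bar\kappa_j^-$ and the measures $\bar\sigma_j^+,\bar\sigma_j^-$ are mutually singular. To do so, multiply each left side by the Radon--Nikodym derivative of the minimum of the two images with respect to its own image. By induction, $\bar\sigma_j^+-\bar\sigma_j^-=\delta_{\bar h}*\bar\mu^{t_j}-\bar\mu^{t_j}$. So (R$_d$) for $\bar\mu$ gives
\begin{equation}\label{emass}
\|\sigma_j^\pm\|\le c\,2^{-j}(1+j)^d,\qquad0\le j\le J.
\end{equation}
By (D),
\[
\int\rho\,d\kappa_j^\pm+\int\rho\,d\sigma_j^\pm\le\int\rho\,d\sigma_{j-1}^\pm+c\,\|\sigma_{j-1}^\pm\|\,2^jr.
\]
Summing over $j$ and using \eqref{emass}, we get
\begin{equation}\label{emoment}
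\sum_{j=0}^J\int\rho\,d\kappa_j^\pm\le c\,r(1+J)^{d+1}.
\end{equation}

Since $\bar\kappa_j^+=\bar\kappa_j^-$, disintegration provides a measure $\gamma_j$ on $G\times G$ with marginals $\kappa_j^+$ and $\kappa_j^-$, carried by the pairs $(x,y)$ with $y^{-1}x\in N$. As $n-t_j\ge n/2$ and $\log n\le r\le r\rho(x)$, property (A) applies and yields
\[
\|(\kappa_j^+-\kappa_j^-)*\mu^{n-t_j}\|\le\frac c{\sqrt n}\int(\rho(x)+\rho(y)+r)\,d\gamma_j(x,y).
\]
The masses of the $\gamma_j$ sum to at most $1$, and
\[
\delta_h*\mu^n-\mu^n=\sum_{j=0}^J(\kappa_j^+-\kappa_j^-)*\mu^{n-t_j}+(\sigma_J^+-\sigma_J^-)*\mu^{n-t_J}.
\]
Now \eqref{emass} and \eqref{emoment} give $\ell_n(h)\le c\,r\,n^{-1/2}(1+J)^{d+1}$.
\end{proof}

\begin{lemma}\label{lcompact}
Suppose {\rm (i)} holds with $m=1$. Let $N$ be a compact normal subgroup such that $(g_0W)^k$ contains a coset of $N$ for some $k\ge2$. Then the walk absorbs $N$, and {\rm (D)} for $\bar\mu$ implies {\rm (D)} for $\mu$.
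\end{lemma}

\begin{proof}
The $k$-th convolution power of $\chi_{g_0W}$ is continuous, and positive on $(g_0W)^k$. It is therefore bounded below on $NO$ for some non-empty, relatively compact open set $O$. So we can write $\mu^k=\varepsilon\lambda+(1-\varepsilon)\nu$, where $\varepsilon\in(0,1)$ and $\lambda,\nu$ are probability measures, with $\lambda$ invariant under left translation by $N$. Since $N$ is normal, every convolution product with a factor $\lambda$ has the same invariance. Hence $\ell_{kj}(w)\le2(1-\varepsilon)^j$ for $w\in N$, which implies (A). The last assertion holds because $\rho(g)\le\bar\rho(\bar g)+c$.
\end{proof}

\section{Lie groups of exponential growth}\label{s5}

In this section $G$ is an amenable Lie group with finitely many components, and is not of polynomial growth. Let $\gotg$ be its Lie algebra and $\gotn$ the nilradical of $\gotg$. We assume that the connected subgroup with Lie algebra $\gotn$ is simply connected. The exponential map then identifies each abelian ideal $V\subseteq\gotn$ of $\gotg$ with a closed normal subgroup of $G^c$, which we often write additively.

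The word lengths of $G$ and $G^c$ are comparable on $G^c$. By a theorem of Varopoulos \cite{V1}, a closed connected subgroup of a connected Lie group is at most exponentially distorted. So for any such $V$, with a Euclidean norm $|\cdot|$,
\begin{equation}\label{edist}
|w|\le e^{c\rho(w)},\qquad w\in V.
\end{equation}

\begin{lemma}\label{lstruct}
There exist an abelian ideal $V=V_0\oplus V_1\subseteq\gotn$, where $V_0$ is an ideal and $V_1$ is a non-zero subspace, a non-zero continuous homomorphism $\alpha\colon G^c\to\Ri$, and a vector space $M$ of linear maps $V\to V_0$ vanishing on $V_0$, with the following properties.

{\rm (a)} The representation $\pi(g)=\Ad(g)|_V$ of $G^c$ has the form
\[
\pi(g)=(I+y(g))\Lambda(g),\qquad y(g)\in M,\qquad\Lambda(g)=P_0(g)\oplus e^{\alpha(g)}P_1(g).
\]
Here $\Lambda$ is a representation preserving $V_0$ and $V_1$ and normalizing $M$. The operators $P_1(g)$ are orthogonal for a suitable inner product, and $\|P_0(g)\|\le c\rho(g)^c$.

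{\rm (b)} The set $MV_1$ spans $V_0$.

{\rm (c)} There is a linear map $Z\colon M\to\gotg$ with $\pi(\exp Zz)=I+z$ for $z\in M$.

{\rm (d)} $\rho(w)\le c\log(2+|w|)$ for all $w\in V$.
\end{lemma}

\begin{proof}
By amenability, $G^c$ is compact modulo its radical \cite[Theorem~3.8]{Pa}. In an irreducible real representation of $G^c$, the radical of $\gotg$ acts through the center of the image, hence by real or complex scalars, and a Levi subgroup has compact image. So each $g$ acts as $e^{\alpha(g)}$ times an orthogonal map, for a suitable inner product and a homomorphism $\alpha\colon G^c\to\Ri$. Call $\alpha$ the {\it weight}. The weights of an arbitrary finite-dimensional representation are those of its composition factors.

If all weights of $\Ad$ vanished, $G$ would have polynomial growth \cite{Gu}. The weights on $\gotg/\gotn$ do vanish, because $G^c$ acts trivially on the radical modulo $\gotn$, and through a compact group on the semisimple quotient. So $\gotn$ has a non-zero weight. Among the ideals of $\gotg$ in $\gotn$ which have a non-zero weight, let $V$ be one of least dimension. Let $V_0$ be a maximal ideal of $\gotg$ properly contained in $V$. All weights of $V_0$ vanish, and $V/V_0$ is irreducible with a weight $\alpha\ne0$.

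Choose $A\in\gotg$ with $d\alpha(A)=1$. Decompose $\gotg=\bigoplus_t\gotg^t$ according to the real parts $t$ of the eigenvalues of $\ad A$, so that $[\gotg^s,\gotg^t]\subseteq\gotg^{s+t}$. Then $V_0=V\cap\gotg^0$, and $V=V_0\oplus V_1$ with $V_1=V\cap\gotg^1$. For $t\ne0$ we have $[\gotg^t,V_0]\subseteq V_0\cap\gotg^t=0$. Also $[\gotg^t,V_1]\subseteq V\cap\gotg^{t+1}$. Hence $\gotg^t$ annihilates $V$ unless $t\in\{0,-1\}$. The space $M=\ad(\gotg^{-1})|_V$ maps $V$ into $V_0$ and annihilates $V_0$, while $\gotg^0$ preserves $V_0$ and $V_1$ and normalizes $M$.

Since $G^c$ is connected, $\pi$ has the form stated in (a). In a basis adapted to a composition series, $P_0$ is block triangular with orthogonal diagonal blocks. This gives the polynomial bound. For (c), take a linear right inverse $Z$ of the surjection $\gotg^{-1}\to M$, and note that $z^2=0$ for $z\in M$.

The subspace $V_1+[\gotg^{-1},V_1]$ is an ideal having the weight $\alpha$. It equals $V$ by minimality, which proves (b). The centralizer of $V$ is an ideal containing $\gotg^1\supseteq V_1$. It therefore contains $V$, so $V$ is abelian.

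Finally, conjugation by $\exp(-tA)$ preserves $V_1$ and multiplies norms there by $e^{-t}$. This gives (d) for $w\in V_1$. Fix a basis $e_1,\ldots,e_q$ of $M$. By (b), each $w\in V_0$ can be written as
\begin{equation}\label{espan}
w=\sum_{l=1}^qe_lx_l,\qquad x_l\in V_1,\quad|x_l|\le c|w|.
\end{equation}
Since $e_lx_l=\pi(\exp Ze_l)x_l-x_l$, we get (d) on $V_0$, and hence on $V$.
\end{proof}

We shall need the walk $\alpha(X_n)$ to oscillate a bounded number of times.

\begin{lemma}\label{losc}
Let $(S_j)$ be a random walk on $\Ri$, started at $0$, whose steps have mean zero and finite non-zero variance. Fix an integer $q\ge0$. For $a\ge1$, let $\tau_0<\sigma_1<\tau_1<\cdots<\sigma_q<\tau_q$ be the successive first times at which $S_{\tau_i}\ge a$ and $S_{\sigma_i}\le0$. Then $\Pb(\tau_q>J)\le caJ^{-1/2}$ for all $J\in\Ni$, with $c$ independent of $a$ and $J$.
\end{lemma}

\begin{proof}
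The first strict ascending ladder epoch $\theta$ satisfies $\Pb(\theta>J)\le cJ^{-1/2}$, and the ladder height has finite mean \cite[XII.7, XVIII.5]{Fe}. The number of ladder epochs needed to rise by at least $x\ge1$ has mean at most $cx$. So by Wald's identity the actual rise has mean at most $cx$, and the time $\theta_x$ it takes satisfies $\Ei\min\{\theta_x,J\}\le cx\sqrt J$. The same is true of descents.

Of our $2q+1$ passages, the first must cover the distance $a$. Each later one must cover a distance between $a$ and the actual displacement during the preceding passage. By the strong Markov property, all these distances have mean at most $ca$. Thus $\Ei\min\{\tau_q,J\}\le ca\sqrt J$.
\end{proof}

The next proposition is the main step in the paper. When $V_0=0$, one visit of $\alpha(X_n)$ to a high level suffices to absorb a large translation. When $V_0\neq0$, we combine several high visits, separated by low visits at which fresh noise enters through $M$.

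\begin{prop}\label{pabs}
Let $\mu$ be admissible, with $m=1$ and $g_0\in G^c$ in {\rm (i)}. Let $V$ have the properties listed in Lemma~\ref{lstruct}. Put $V'=V_0$ if $V_0\ne0$, and $V'=V$ otherwise. Then the walk absorbs $V'$.
\end{prop}

\begin{proof}
{\it Step 1: extracting noise.} Take independent random variables $b,z,v$ as follows: $b$ is uniform on a small neighborhood of $g_0$ in $G^c$; $z$ is uniform on a small ball of $M$; and $v\in V$ has a smooth density supported near $0$. The law $\lambda$ of $b\exp(Zz)v$ has a bounded density supported in $g_0W$. Thus $\mu=\varepsilon\lambda+(1-\varepsilon)\nu$ for a probability measure $\nu$ and a new $\varepsilon\in(0,1)$. We realize the steps $\xi_k$ accordingly, and call a step {\it marked} if it is drawn from $\lambda$.

Let $t_1<t_2<\cdots$ be the times $k$ at which $\xi_k$ is marked and $X_k\in G^c$. Put $t_0=0$ and $Y_j=X_{t_j}$. (If $G$ is connected, these are simply the marked times.) The image of the walk in the finite group $F=G/G^c$ is irreducible by (i), so $t_1$ has an exponential tail. The times $t_j$ do not depend on the variables $z,v$. Hence
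\[
Y_j=Y_{j-1}B_j\exp(Zz_j)v_j,
\]
where the pairs $(B_j,t_j-t_{j-1})$, the $z_j$ and the $v_j$ form three independent i.i.d.\ sequences, with $B_j\in G^c$ and $z_j,v_j$ distributed as $z,v$. Since $\rho(Y_1)\le\sum_{k\le t_1}\rho(\xi_k)$, Wald's second identity shows that $\rho(Y_1)$ and $\rho(B_1)$ have finite second moments.

We have $\Lambda(\exp Zz)=\Lambda(v)=I$. Therefore $\Lambda(Y_j)$ and $S_j=\alpha(Y_j)$ depend only on $B_1,\ldots,B_j$. The random walk $(S_j)$ has finite variance. The variance is non-zero because $\alpha(b)$ is not constant.

To see that $\Ei S_1=0$, choose representatives $s(x)\in G$ for $x\in F$, with the trivial coset represented by $e$. Put $\beta(x,g)=\alpha(s(x)g\,s(xg)^{-1})$. Then $\beta(x,gg')=\beta(x,g)+\beta(xg,g')$. So $\eta(g)=\sum_{x\in F}\beta(x,g)$ is a continuous homomorphism $G\to\Ri$, and
\[
S_1=\sum_{k=1}^{t_1}\beta(X_{k-1}G^c,\xi_k).
\]
The expected numbers of visits to the points of $F$ at times $0,\ldots,t_1-1$ form an invariant measure for the walk on $F$, because $X_0$ and $X_{t_1}$ both lie in $G^c$. These numbers are therefore equal. It follows that $\Ei S_1$ is a multiple of $\int\eta\,d\mu=0$.

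\smallskip
{\it Step 2: a good event.} Fix $w\in V'$. We may assume that $n$ is large. Put
\[
q=\dim M,\qquad J=\lfloor n/(2\Ei t_1)\rfloor,\qquad a=c_2(\rho(w)+\log n),
\]
where $c_2\geq1$ will be chosen below. Define $\tau_i,\sigma_i$ as in Lemma~\ref{losc}. Let $\cf_0$ be generated by the $(B_j,t_j)$ with $j\le J$ and by the steps after time $t_J$. The variables $z_j,v_j$ with $j\le J$ are independent of $\cf_0$. Consider the $\cf_0$-measurable event
\[
\Omega_0=\Big\{t_J\le n,\ \max_{j\le J}\rho(B_j)\le n,\ \tau_q\le J\Big\}.
\]
By Chebyshev's inequality and Lemma~\ref{losc}, its complement has probability at most $can^{-1/2}$. On $\Omega_0$, Lemma~\ref{lstruct}(a) gives $\|P_0(Y_j)^{-1}\|\le n^{c_1}$ for all $j\le J$, with $c_1$ independent of $c_2$.

Write $g\cdot z=\Lambda(g)z\Lambda(g)^{-1}$ for $z\in M$, and give $M$ the Hilbert--Schmidt norm. On $\Omega_0$, since $S_{\sigma_i}\le0$, we have
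\begin{equation}\label{evalley}
|Y_{\sigma_i}\cdot z|\ge n^{-c_1}|z|,\qquad z\in M,\ 1\le i\le q.
\end{equation}
The cocycle identity $y(gh)=y(g)+g\cdot y(h)$ gives
\[
y(Y_j)-y(Y_{j-1})=Y_{j-1}\cdot y(B_j)+Y_j\cdot z_j.
\]
Put $y_i=y(Y_{\tau_i})$, and $u_i=y_i-y_{i-1}$ for $1\le i\le q$. Given $\cf_0$, the vector $u_i$ depends only on the $z_j$ with $\tau_{i-1}<j\le\tau_i$.

Fix $i$, and condition on $\cf_0$ and on all $z_j$ with $j\ne\sigma_i$. Then the $u_l$ with $l\ne i$ are fixed, and $u_i$ is a fixed vector plus $Y_{\sigma_i}\cdot z_{\sigma_i}$. Take a unit vector of $M$ orthogonal to those $u_l$. By \eqref{evalley}, the component of $u_i$ in that direction has conditional density at most $cn^{c_1}$.

Let $\Omega_1\subseteq\Omega_0$ be the event that every $u_i$ is at distance at least $n^{-c_1-1}$ from the span of the others. We have shown that $\Pb(\Omega_0\setminus\Omega_1)\le c/n$. On $\Omega_1$ the $u_i$ form a basis of $M$, and the coordinates of any $z\in M$ in this basis are at most $n^{c_1+1}|z|$ in modulus. The event $\Omega_1$ belongs to $\cf_1=\cf_0\vee\sigma(z_1,\ldots,z_J)$.

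\smallskip
{\it Step 3: decomposing $w$.} On $\Omega_1$ we claim that
\begin{equation}\label{edecomp}
w=\sum_{i=0}^q(I+y_i)x_i',\qquad x_i'\in V_1,\quad|x_i'|\le cn^{c_1+1}|w|,
\end{equation}
with $\cf_1$-measurable $x_i'$. If $V_0=0$, then $q=0$ and $y_0=0$, and we take $x_0'=w$. If $V_0\ne0$, then $w\in V_0$. In this case start from \eqref{espan}, expand each $e_l$ in the basis $u_1,\ldots,u_q$, and use $u_i=(I+y_i)-(I+y_{i-1})$.

Now set $w_i=e^{-S_{\tau_i}}P_1(Y_{\tau_i})^{-1}x_i'\in V_1$. By Lemma~\ref{lstruct}(a), \eqref{edecomp} and \eqref{edist},
\[
w=\sum_{i=0}^q\pi(Y_{\tau_i})w_i,\qquad|w_i|\le c\,e^{-a}n^{c_1+1}e^{c\rho(w)}.
\]
We fix $c_2$ so large that the last bound is at most $c/n$.

\smallskip
{\it Step 4: the coupling.} Since $V$ is abelian and normal in $G^c$, each $\pi(Y_j)$ with $j\le J$ is $\cf_1$-measurable. Moving the factors $v_j$ to the left, we have on $\Omega_1$
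\[
X_n=\Big(\sum_{j=1}^J\pi(Y_j)v_j\Big)X',
\]
where $X'\in G$ is $\cf_1$-measurable. Thus $wX_n$ is obtained from $X_n$ by replacing $v_{\tau_i}$ with $v_{\tau_i}+w_i$ for $0\le i\le q$. The $v_j$ are independent of $\cf_1$ and have a smooth compactly supported density. So on $\Omega_1$ the conditional laws of $wX_n$ and $X_n$ given $\cf_1$ differ by at most $c\sum_i|w_i|\le c/n$ in total variation. We conclude that
\[
\ell_n(w)\le c/n+2(1-\Pb(\Omega_1))\le c\,(\rho(w)+\log n)n^{-1/2}.\qedhere
\]
\end{proof}

\begin{cor}\label{cnormal}
Let $\mu$ be as in Proposition~\ref{pabs}. There is a closed normal subgroup $N$ of $G$, of positive dimension, such that the walk absorbs $N$, and such that {\rm (D)} for the image $\bar\mu$ on $G/N$ implies {\rm (D)} for $\mu$.
\end{cor}

\begin{proof}
Let $N_1$ be a minimal non-zero ideal of $\gotg$ contained in $V'$. Since $\gotn$ acts nilpotently, $[\gotn,N_1]$ is a strictly smaller ideal, hence zero. So the finitely many conjugates $N_1,\ldots,N_k$ of $N_1$ under $G$ lie in the center of $\gotn$. Their sum $N$ is a closed normal vector subgroup of $G$.

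Every conjugate of $V$ has the properties listed in Lemma~\ref{lstruct}. Hence the walk absorbs each $N_i$, and (d) holds on each $N_i$. Write $w\in N$ as $\sum_iw_i$ with $w_i\in N_i$ and $|w_i|\le c|w|$. By (d) and \eqref{edist},
\begin{equation}\label{elog}
\rho(w)\le\sum_i\rho(w_i)\le c\log(2+|w|)\le c'\rho(w).
\end{equation}
As $\ell_n$ is subadditive, the walk absorbs $N$.

Choose a section $s\colon G/N\to G$ with $s(\bar e)=e$ and $\rho(s(x))\le\bar\rho(x)$. Then
\[
X_k=\zeta_1\cdots\zeta_k\,s(\bar X_k),\qquad\zeta_j=s(\bar X_{j-1})\,\xi_j\,s(\bar X_j)^{-1}\in N.
\]
Put $R=2\max_{j\le n}\bar\rho(\bar X_j)+\max_{j\le n}\rho(\xi_j)$. For $k\le n$, \eqref{edist} gives $|\zeta_1+\cdots+\zeta_k|\le ne^{cR}$. So $\rho(X_k)\le c(R+\log n)$ by \eqref{elog}. If $\bar\mu$ satisfies (D), then $\Ei R\le c\sqrt n$ by \eqref{emaxstep}, and (D) follows for $\mu$.
\end{proof}

\section{Proof of Theorems~\ref{tmain}, \ref{tgrad} and \ref{tlc}}\label{s6}

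\begin{prop}\label{pall}
Let $G$ be amenable and almost connected, and let $\mu$ be admissible. Then $\mu$ satisfies {\rm (D)} and {\rm (R$_d$)} for some $d$. If $G$ is a Lie group, one may take $d=\dim G$.
\end{prop}

\begin{proof}
First let $G$ be a Lie group, so that it has finitely many components. We argue by induction on $\dim G$. If $G$ has polynomial growth, Proposition~\ref{ppoly} applies. Otherwise replace $\mu$ by a power, so that $m=1$ and $g_0\in G^c$ in (i).

The nilradical of $G^c$ has a largest compact subgroup $C$. It is a torus, normal in $G$ and central in $G^c$, and it is trivial exactly when the nilradical is simply connected. If $C$ is non-trivial, take $N=C$. Then $(g_0W)^k\supseteq g_0^k(W\cap C)^k=g_0^kC$ for large $k$, so Lemma~\ref{lcompact} applies. If $C$ is trivial, take $N$ from Corollary~\ref{cnormal}.

In both cases $G/N$ has smaller dimension, so $\bar\mu$ satisfies (D) and (R$_{\dim G-1}$). Hence $\mu$ satisfies (D), and the walk absorbs $N$. Proposition~\ref{pext} gives (R$_{\dim G}$).

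For general almost connected $G$, again assume $m=1$. By \cite[Section~4.6]{MZ}, the neighborhood $W$ contains a compact normal subgroup $N$ such that $G/N$ is a Lie group. Apply the case just proved to $G/N$, and then Lemma~\ref{lcompact} with $k=2$ and Proposition~\ref{pext}.
\end{proof}

Now let $G$ and $\mu$ be as in Theorem~\ref{tlc}, which includes the setting of Theorem~\ref{tmain}. If (I) holds, Proposition~\ref{ppoly} or \ref{pall} gives (D) and (R$_d$). Then (IV) is immediate, and (II) follows from Corollary~\ref{ccrit}. Taking $r=1+\log n$ in (R$_d$) gives $\ell_n(u)\le cn^{-1/2}(\log n)^{d+1}$ for $u\in U$ and $n\ge2$. With subadditivity and Proposition~\ref{ppoly}, this proves the gradient estimates of Theorems~\ref{tgrad} and \ref{tlc}.

The implications (II)$\Leftrightarrow$(III) and (IV)$\Rightarrow$(V) are clear. It remains to prove (II)$\Rightarrow$(V)$\Rightarrow$(I), and for this $G$ may be arbitrary. By the subadditive ergodic theorem, $\rho(X_n)/n$ converges almost surely and in mean to a constant $\gamma\ge0$. Condition (V) says that $\gamma=0$.

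If $\gamma>0$, then $\|\mu^{(k+1)n}-\mu^{kn}\|\to2$ as $n\to\infty$, for each $k$. But (II) bounds this norm by $c/k$. Thus (II) implies (V).

Suppose that $\gamma=0$. Every continuous homomorphism $\eta\colon G\to\Ri$ satisfies $|\eta|\le c\rho$, so the law of large numbers shows that $\mu$ is centered. If $G$ were not amenable, Reiter's criterion \cite{Pa} would give $\|f\|_2\le c\Gamma_2(f)$ for all $f\in L^2$. By \eqref{eenergy} for $\mu^m$ we would have $\|T^n\|_{2\to2}\le ce^{-bn}$ for some $b>0$. Since $|U^r|\le ce^{cr}$, this would yield
\[
|U|\,\mu^n(U^r)\le(T^n\chi_U,\chi_{U^{r+1}})\le ce^{-bn+cr},
\]
and hence $\gamma>0$. So (V) implies (I), and the three theorems are proved. \hfill$\Box$

\bigskip
\noindent{\bf Remark.}
The powers $n^{-1}$ and $n^{-1/2}$ are optimal whenever (I) holds and $G$ is not compact. By (D), there is an integer $R\le c\sqrt n$ with $\mu^n(U^R)\ge9/10$. Choose $h$ with $\rho(h)=2R+1$, so that $hU^R$ and $U^R$ are disjoint. Then $\ell_n(h)\ge1$, whence $\sup_{u\in U}\ell_n(u)\ge c^{-1}n^{-1/2}$.

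On the other hand, (R$_d$) gives $\ell_{kn}(h)\le1/5$ for a large $k$ independent of $n$. This forces $\mu^{kn}(U^R)\le3/5$, so $\|\mu^{kn}-\mu^n\|\ge1/2$. Thus $\|\mu^{n+1}-\mu^n\|$ is not $o(1/n)$.

\section{Sublaplacians}\label{s7}

\noindent{\bf Proof of Theorem~\ref{tsub}.}
Write $S_t=e^{-tH}$. For each $t>0$ the kernel $K_t$ is smooth and strictly positive, and both $K_t$ and its time derivative obey Gaussian upper bounds (see \cite[Section~8]{D1}). So $K_1\,dg$ satisfies (i) and (ii), and $y(t)=\|HS_t\|_{1\to1}$ is finite and non-increasing. If $y(t)\le c/t$ for $t\ge1$, integration over $[n,n+1]$ shows that $S_1$ is analytic in $L^1$. Then Theorem~\ref{tmain} shows that $G$ is amenable and $H$ is centered.

Conversely, suppose that $G$ is amenable and $H$ is centered. Theorem~\ref{tmain} gives $\|(I-S_1)S_t\|_{1\to1}\le c/t$ for $t\ge1$. Put $B=\int_0^1(I-S_s)\,ds$. With $\ell_n$ defined by $\mu=K_1\,dg$, we have
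\[
\|BS_n\|_{1\to1}\le\int_0^1\!\int_G\ell_n(g)K_s(g)\,dg\,ds.
\]
This tends to $0$ by Theorem~\ref{tgrad} and dominated convergence. Fix $n_0$ with $\|BS_{n_0}\|_{1\to1}\le1/4$. Since $I-S_1=H(I-B)$,
\[
HS_t=(I-S_1)S_t+BS_{n_0}\,HS_{t-n_0},\qquad t>n_0.
\]
For $t\ge2n_0$ this gives $t\,y(t)\le c+\frac12(t-n_0)\,y(t-n_0)$. Hence $t\,y(t)$ is bounded on $[1,\infty)$. Finally, $HS_t$ is convolution by a function of $L^1$ norm $y(t)$, which gives the estimate in every $L^p$. \hfill$\Box$

\section{Counterexamples}\label{s8}

\noindent{\bf Proof of Theorem~\ref{tcounter}.}
Let $G=\Ri^2\times\Ri\times\Ri$, with the product
\[
(x,a,b)(x',a',b')=\Big(x+e^a\begin{pmatrix}1&b\\0&1\end{pmatrix}x',\ a+a',\ b+b'\Big).
\]
Let $a_s,b_s,W_s,W_s'$ be independent standard Brownian motions, and put
\[
x_2(t)=\int_0^te^{a_s}\,dW_s,\qquad x_1(t)=\int_0^te^{a_s}\,dW_s'+\int_0^tb_s\,dx_2(s).
\]
Then $(x_1(t),x_2(t),a_t,b_t)$ is Brownian motion on $G$ for the coordinate basis of the Lie algebra. Its density at time $t$ is the heat kernel $K_t$ of $-\sum_iA_i^2$, where the $A_i$ are the corresponding right invariant fields divided by $\sqrt2$. Left multiplication by $h=(0,0,2)$ adds $2$ to the ratio $x_1/x_2$. Testing on the set $\{x_1/x_2>1\}$, we get
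\begin{equation}\label{eratio}
\|\partial_hK_t\|_1\ge\Pb(|x_1(t)|<|x_2(t)|).
\end{equation}

Put $Q=\int_0^te^{2a_s}\,ds$ and $\bar s=Q^{-1}\int_0^tse^{2a_s}\,ds$. Integration by parts gives $\int_0^tb_s\,dx_2(s)=\int_0^t(x_2(t)-x_2(s))\,db_s$. So, given the paths $a$ and $W$, the variable $x_1(t)$ is a centered Gaussian of variance
\[
\Sigma^2=Q+\int_0^t(x_2(t)-x_2(s))^2\,ds.
\]
Given $a$ alone, $x_2(t)$ is a centered Gaussian of variance $Q$, and $\Sigma^2$ has mean $Q(1+\bar s)$. Thus, with conditional probability at least $1/2$, we have both $|x_2(t)|\ge\sqrt Q/4$ and $\Sigma^2\le4Q(1+\bar s)$. By \eqref{eratio},
\[
\|\partial_hK_t\|_1\ge c\,\Ei(1+\bar s)^{-1/2}.
\]

Let $\sqrt t\le u\le t$. Consider the event that $a_s\ge\sqrt u$ on $[u/3,u/2]$, that $a_u\le-\sqrt u$, and that $a_s-a_u\le\sqrt u$ on $[u,t]$. By scaling, independence of increments and the reflection principle, its probability is at least $c\sqrt{u/t}$. On this event $Q\ge(u/6)e^{2\sqrt u}\ge t^2$ for large $t$, and $a_s\le0$ on $[u,t]$. So $\bar s\le u+t^2/Q\le u+1$. Therefore
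\[
\Ei(1+\bar s)^{-1/2}\ge\frac12\int_{\sqrt t}^t\Pb(\bar s\le u+1)\,(2+u)^{-3/2}\,du\ge c\,t^{-1/2}\log t.
\]
This proves the theorem. \hfill$\Box$

\bigskip
\noindent{\bf Proof of Proposition~\ref{plamp}.}
Let $\nu$ be uniform on the lamp group at the origin, and let $\beta$ be uniform on $\{0,\pm e_1,\pm e_2\}\subseteq\Zi^2$. The measure $\mu=\nu*\beta*\nu$ is symmetric, and its finite support contains $e$ and generates the group. So $\mu$ is admissible, and (I) holds.

Let $R_n$ be the number of sites visited by the projected walk up to time $n$. By the theorem of Dvoretzky and Erd\H os \cite{DE} and a time change, $R_n(\log n)/n$ converges in probability to a constant $c_0>0$. The visited set is connected, so $\rho(X_n)\le cR_n$, and (V) follows.

Given the projected path, the lamps at the visited sites are independent and uniform. The number of lit lamps of $X_n$ is therefore $(c_0/2+o(1))n/\log n$ in probability. Hence $\|\mu^{(k+1)n}-\mu^{kn}\|\to2$ for every $k$, and (II) fails. \hfill$\Box$

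\bigskip
\noindent{\bf Remark.}
The second moment in Theorem~\ref{tmain} is needed already on $\Ri$. Let $\varphi\ge0$ be increasing, with $\varphi(x)=o(x^2)$ as $x\to\infty$. Put $a_j=(j!)^2$ and $\varepsilon_j=a_jN_j^{-2}$, where the $N_j$ increase so fast that
\[
\sum_j\varepsilon_j\le\frac12,\qquad\sum_j\varepsilon_j(N_j+\varphi(N_j))<\infty,\qquad\sum_{i>j}\varepsilon_iN_i\le N_j^{-1}.
\]
Add a multiple of a Gaussian measure to $\sum_j\varepsilon_j\delta_{N_j}$ so as to obtain a centered probability measure $\mu$. It is spread out, and $\int\varphi(|x|)\,d\mu<\infty$. At $\theta_j=2\pi/N_j$,
\[
\widehat\mu(\theta_j)-1=\int(e^{i\theta_jx}-1-i\theta_jx)\,d\mu(x)=-2\pi i\varepsilon_j+o(\varepsilon_j),
\]
because everything except the atom at $N_j$ contributes $O(N_j^{-2}(1+\sum_{i<j}a_i))$. For $n=\lfloor k/\varepsilon_j\rfloor$ we get $n\,|1-\widehat\mu(\theta_j)|\,|\widehat\mu(\theta_j)|^n\to2\pi k$ as $j\to\infty$. Since $k$ is arbitrary, $T$ is not analytic in $L^2$, and so not in $L^1$.

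\end{document}
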